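\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\renewcommand{\P}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\err}{\mathrm{err}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\cum}{\operatorname{cum}}
\newcommand{\dens}{\operatorname{d}}

\begin{document}
\title{Coding radii of finitary isomorphisms\\ over finitely generated groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Seward proved that over any countably infinite group, finite-alphabet i.i.d.\ processes of equal entropy are finitarily isomorphic. Which moments the coding radii can have was known only over $\mathbb Z$.

We solve this problem over every infinite finitely generated group, including non-amenable groups and torsion groups. If the group has degree of growth $D\le\infty$, then all equal-entropy pairs admit isomorphisms with finite $\theta$-moments if and only if $\theta<D/2$. In general the tail of the coding radius can be made $O(|B_r|^{-c})$, where $B_r$ is the ball of radius $r$ and $c>0$ is absolute. It cannot decay faster than every power of $|B_r|$ unless the two marginals are permutations of each other. Thus, apart from that case, exponential tails are attainable exactly over the groups of exponential growth.
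\end{abstract}

Let $G$ be an infinite group with a fixed finite symmetric generating set. Write $B_r$ for the ball of radius $r$ around the identity $e$ in the word metric, and put $v(r)=|B_r|$. A \emph{process} is a random configuration on $G$ with a finite alphabet, whose law is invariant under left translations. A \emph{factor map} is a measurable equivariant map between processes. The \emph{coding radius} $R_\phi$ of a factor map $\phi$ on $X$ is the least $r$ such that, given the observed pattern $X_{B_r}$, the symbol $\phi(X)_e$ is a.s.\ constant. We call $\phi$ \emph{finitary} if $R_\phi<\infty$ a.s., and a \emph{block} map if $R_\phi$ is bounded. An isomorphism is finitary if it and its inverse are.

Let $p$ be a probability vector with finitely many entries, all positive. We write $p^G$ for the i.i.d.\ process with marginal $p$. The mean of the information $-\log p(X_e)$ is the entropy $H(p)$, and its variance is denoted by $\sigma_p^2$.

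Over $\mathbb Z$, Ornstein \cite{O} proved that $H(p)=H(q)$ implies isomorphism, and Keane and Smorodinsky \cite{KS} made the isomorphism finitary. Its coding radii cannot be small in general. By work of Parry \cite{P}, Krieger \cite{K} and Schmidt \cite{Sch}, finite expected radii in both directions force $q$ to be a permutation of $p$. Harvey and Peres \cite{HP} showed that a finite moment of order $\frac12$ already forces $\sigma_p=\sigma_q$. Gabor \cite{G1} showed that $\frac12$ is the exact threshold, by constructing isomorphisms with tails $O(r^{-1/2}\log^{O(1)}r)$.

The qualitative theorem has been extended to all groups. Ornstein and Weiss \cite{OW} treated amenable groups, and Bowen \cite{B} treated all countably infinite groups when both alphabets have at least three letters. Seward \cite{S} removed that restriction and obtained finitary isomorphisms; see also Meyerovitch and Spinka \cite{MS}. These results give no rates. If $G$ has an element of infinite order, one can apply the code of \cite{G1} along the cosets of a cyclic subgroup and get all moments below $\frac12$. We know of no better bound in the literature, and of none at all for torsion groups. In the other direction, Gabor \cite{G2} extended the Harvey--Peres obstruction to $\mathbb Z^d$, where it appears at the moment $d/2$, and proved a Schmidt-type theorem there under exponential tails.

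Our main result gives a rate over every group, in terms of its growth alone.

\begin{thm}\label{main}
There is an absolute constant $c>0$ with the following property. If $G$ is an infinite finitely generated group and $H(p)=H(q)$, then there is a finitary isomorphism $\phi$ from $p^G$ to $q^G$ with
\begin{equation}\label{tail}
\P[R_\phi>r]=O(v(r)^{-c}),\qquad \P[R_{\phi^{-1}}>r]=O(v(r)^{-c}).
\end{equation}
If $G$ has polynomial growth, then for every $c<\frac12$ there is such an isomorphism.
\end{thm}

The next theorem shows that a power of $v(r)$ is the right order of magnitude over every group, and that $\frac12$ is the right exponent under polynomial growth.

\begin{thm}\label{obs}
Suppose $H(p)=H(q)$. Let $\phi$ be a finitary factor map from $p^G$ onto $q^G$, and put $V=v(R_\phi)$.
\begin{enumerate}
\item[(i)] If $G$ is amenable and $\E V^{1/2}<\infty$, then $\sigma_p\le\sigma_q$.
\item[(ii)] Let $m$ be the sum of the sizes of the two alphabets. If $\phi$ is an isomorphism and $\E V^{m^2}<\infty$, then $q$ is a permutation of $p$.
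\end{enumerate}
\end{thm}

By Gromov's theorem and its complements \cite{Ba,Gr,DW}, either $v(r)\asymp r^D$ for an integer $D\ge1$, or $v(r)/r^A\to\infty$ for every $A$. In the second case put $D=\infty$.

\begin{cor}\label{cor}
Suppose $H(p)=H(q)$.
\begin{enumerate}
\item[(i)] If $0<\theta<D/2$, there is an isomorphism from $p^G$ to $q^G$ whose two coding radii have finite $\theta$-moments. If $\theta\ge D/2$ and $\sigma_p\ne\sigma_q$, there is none.
\item[(ii)] If $q$ is not a permutation of $p$, an isomorphism whose two coding radii have exponential tails exists if and only if $G$ has exponential growth.
\end{enumerate}
\end{cor}

Pairs with $\sigma_p\neq\sigma_q$ exist, for instance $(\frac12,\frac18,\frac18,\frac18,\frac18)$ and $(\frac14,\frac14,\frac14,\frac14)$. So finite expected coding radii are available for all equal-entropy pairs exactly when $D\ge3$, that is, when $G$ is neither virtually $\mathbb Z$ nor virtually $\mathbb Z^2$.

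The absolute constant that our proof gives is very small, and we do not determine the best $c$ for groups of superpolynomial growth. Over $\mathbb Z$ the bound of \cite{G1} is sharper than ours.

\subsubsection*{Proof outline of Theorem \ref{main}}

As in \cite{B,S}, we join the two processes by a chain in which consecutive members share a factor. Given the shared factor, each member consists of independent letters.

One link of the chain is built by the method of Keane and Smorodinsky \cite{KS}. The shared factor divides $G$ into nested finite cells, and a marriage lemma is applied in the cells, in alternating directions. Since the letters are conditionally independent, the cells need not be F{\o}lner sets. We only need the information in a cell to be close to its mean. The cells are cut out by the same factor that governs the laws of the letters, so this concentration needs an argument.

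The chain itself must work for a two-letter alphabet, where no letter can serve as a marker. Let $X\sim p^G$, and let $N$ be an independent i.i.d.\ process of small entropy. For suitable random sets $S$, we erase the letters of $X$ in $S$ and replace the lost entropy by $N$ and one more i.i.d.\ process. We start from a set $K$ defined by a pattern of $X$, and reach $S=G$ by four changes, each of which enlarges or shrinks $S$. At the end nothing of $X$ remains, and the result depends on $p$ only through $H(p)$. Unlike \cite{S}, this uses no subgroups of $G$.

Composition preserves a bound of the form (\ref{tail}), with a loss in $c$. To avoid the loss under polynomial growth, we use two devices from \cite{G1}: closely spaced marker scales, and intermediate processes that both neighbouring codes read in compatible stages. Here compatibility comes from giving each letter a rank. All letters of low rank are decoded except with superpolynomially small probability, and they are all that the next code needs.

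\subsubsection*{Organization of the paper}

Section \ref{s1} constructs the cells. Section \ref{s2} builds an isomorphism between two processes with a common factor. Section \ref{s3} constructs the chain and proves Theorem \ref{main}. Section \ref{s4} proves Theorem \ref{obs} and Corollary \ref{cor}, and does not use the earlier sections.

\section{Marker processes}\label{s1}

\subsection{Definitions and a lemma}

The metric on $G$ is $d(g,h)=|g^{-1}h|$, and $v(r+s)\le v(r)v(s)$ for integers $r,s\geq0$. Fix an ordering $s_1=e,s_2,\dots$ of $G$ by non-decreasing word length.

For discrete random variables, $U$ \emph{determines} $U'$ on the event that the conditional law of $U'$ given $U$ is a point mass. This relation is transitive. We often use the mass transport principle: $\E\sum_g M(e,g)=\E\sum_gM(g,e)$ for a diagonally invariant, integrably summable random function $M$. Implied constants may depend on the group and the processes, but not on the level $k$ introduced below.

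\begin{defn}
A \emph{base} is a process $W$ that is a block factor of an i.i.d.\ field $\omega$ (with arbitrary state space) and satisfies $\P[W_e=W_g]<1$ for all $g\ne e$.
\end{defn}

We work with one of two sequences of scales. In both, $r_0$ is a large integer and $n_k=v(r_k)$.
\begin{itemize}
\item \emph{Coarse scales}, for any $G$. Let $r_{k+1}$ be the least integer with $v(r_{k+1})\ge n_k^{100}$, and put $\epsilon_k=n_k^{-1/8}$. Then $r_{k+1}\ge100r_k$ and $n_{k+1}\asymp n_k^{100}$. The symbol $\err_k$ stands for any quantity that is $O(n_k^{-1/8})$.
\item \emph{Fine scales}, for $v(r)\asymp r^D$ and a parameter $0<\delta<\frac14$. Let $r_{k+1}=\lceil r_k^{1+\delta}\rceil$ and $\epsilon_k=n_k^{-1/2+2\delta}$. The symbol $\err_k$ stands for any quantity that is $O(n_k^{-A})$ for every $A$.
\end{itemize}
In both cases $\epsilon_k$ decreases, $\epsilon_{k+1}/\epsilon_k\to0$, and $\epsilon_k\ge n_k^{-1/2}$.

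\begin{defn}
A \emph{cell system} for $W$ is a sequence of maps $\pi_k:G\to G$, $k\ge1$, depending equivariantly on $W$, such that $d(g,\pi_k(g))\le r_k$. We require that $W$ on a fixed ball around $g$ determines $\pi_k(g)$, and that for large $k$ this ball is $gB_{2r_k}$.

Put $\nu_0=\mathrm{id}$ and $\nu_k=\pi_k\circ\nu_{k-1}$. A non-empty set $\nu_k^{-1}(u)$ is a \emph{$k$-cell} with \emph{centre} $u$. The $k$-cell containing $e$ is denoted by $C_k$.
\end{defn}

Every $k$-cell is a union of $(k-1)$-cells, called its \emph{subcells}. For large $k$ we have $d(g,\nu_k(g))\le2r_k$, and $W$ on $gB_{3r_k}$ determines $\nu_1(g),\dots,\nu_k(g)$.

For a function $f$ of $\omega$, write $f_g$ for its translate to $g$.

\begin{lem}\label{cells}
For either sequence of scales, every base has a cell system with the following property. Let $f^k$ be uniformly bounded functions of $\omega$ with mean zero, where $f^k$ depends only on a ball around $e$ with $O(\log n_k)$ sites. Then, outside an event of probability $\err_k$,
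\[
|C_k|\ge n_k^{3/4}\qquad\text{and}\qquad\Bigl|\sum_{g\in C_k}f^k_g\Bigr|\le\epsilon_k|C_k|.
\]
The same system works if further independent i.i.d.\ coordinates are added to $\omega$.
\end{lem}

\subsection{Construction of the markers}\label{rare}

Let $\chi$ be a non-constant $\{0,1\}$-valued process such that $\chi_g$ is a function of $\omega$ on $gB_{r_*}$, and let $\beta=\P[\chi_e=1]$. Choose $t_1,t_2,\dots$ greedily along the ordering so that the balls $B_{r_*},t_1B_{r_*},t_2B_{r_*},\dots$ are disjoint. Then $T_\ell=\{t_1,\dots,t_\ell\}$ lies in a ball around $e$ with $O(\ell)$ sites. For $0<\gamma\le1$, take the largest $\ell$ with $\beta^\ell\ge\gamma$ and put
\[
Q(\chi,\gamma)=\{g:\ \chi\equiv1\text{ on }gT_\ell\}.
\]
This set shrinks as $\gamma$ decreases. Its density lies between $\gamma$ and $\gamma/\beta$.

Now take $r_*$ so that $W_g$ is a function of $\omega$ on $gB_{r_*}$. We define a set $M_k$ of \emph{$k$-markers}.
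\begin{itemize}
\item For coarse scales, $M_k=Q(\chi,n_k^{-9/10})$, where $\chi$ indicates the occurrences in $W$ of a fixed symbol of positive probability.
\item For fine scales, put $\rho_k=r_k/\log^3r_k$ and $\ell=\lceil\log^2n_k\rceil$. Order the words $U_g=(W_{gt})_{t\in T_\ell}$ lexicographically. Let $g\in M_k$ if $U_g<U_h$ for all $h\ne g$ with $d(g,h)\le\rho_k$. Distinct $k$-markers are then more than $\rho_k$ apart.
\end{itemize}
Let $\pi_k(g)=gs_i$ for the least $i\le n_k$ with $gs_i\in M_k$. If there is no such $i$, let $\pi_k(g)=g$. This is a cell system.

\begin{claim}\label{dense}
For both sequences of scales, $\P[B_{r_k}\cap M_k=\emptyset]=O(n_k^{-A})$ for every $A$.
\end{claim}

\begin{proof}
Write $n=n_k$. For coarse scales, the event $\{g\in M_k\}$ depends on $\omega$ at $O(\log n)$ sites. So $B_{r_k}$ contains at least a constant times $n/\log^2n$ sites whose events are independent. Each event has probability at least $n^{-9/10}$, and the bound follows.

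For fine scales write $\rho=\rho_k$. Since $W$ is a base, $\sup_{g\ne e}\P[W_e=W_g]<1$. If $g\ne h$, then a fixed proportion of the $\ell$ pairs $(W_{gt},W_{ht})$ can be chosen to be independent. Hence $\P[U_g=U_h]$ is exponentially small in $\ell$, and so is every atom of $U_e$. In particular, outside probability $\err_k$ there are no ties in $B_{2r_k}$.

As the atoms are small, we can choose a word $U_*$ such that $\P[\min_{B_{3\rho}}U\le U_*]\in[\frac13,\frac12]$. The ball $B_{3\rho}$ is covered by $O(1)$ balls of radius $\rho$. So $\P[\min_{B_\rho}U\le U_*]$ is bounded below. The word $U_g$ depends on $\omega$ within distance $O(\log^2n)$ of $g$, so the words in $B_\rho$ are independent of those outside $B_{2\rho}$. Therefore the event
\[
\min_{B_\rho}U\le U_*<\min_{B_{3\rho}\setminus B_{2\rho}}U
\]
has probability bounded below. On this event the minimum over $B_{3\rho}$ is attained in $B_{2\rho}$, and in the absence of ties it is attained at a marker.

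Finally, $B_{r_k}$ contains at least a constant times $\log^3r_k$ disjoint balls of radius $4\rho$. The translates of the event to these balls are independent.
\end{proof}

\subsection{Proof of Lemma \ref{cells}}

Fix a large $k$, and write $n=n_k$ and $f=f^k$. For $j\le k$ let
\[
\Sigma^j_u=\sum_{g:\ \nu_j(g)=u}f_g,\qquad\text{so that}\qquad\Sigma^j_u=\sum_{z:\ \pi_j(z)=u}\Sigma^{j-1}_z .
\]
By mass transport, $\E\Sigma^j_u=0$. Suppose $j$ is large and $f$ depends only on $B_{r_j}$. Then $|\Sigma^j_u|=O(v(2r_j))$, and $\Sigma^j_u$ is a function of $\omega$ on $uB_{6r_j}$. By Claim \ref{dense} and a union bound over the possible values of $\nu_{k-1}(e)$, the centre of $C_k$ is a $k$-marker outside probability $\err_k$.

\subsubsection*{Coarse scales}

Put $m=n_{k-1}\asymp n^{1/100}$, $r=r_{k-1}$ and $\Sigma_z=\Sigma^{k-1}_z$. The function $f$ depends only on $B_r$, and $|\Sigma_z|=O(m^2)$. By invariance,
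\[
\E(\Sigma^k_e)^2=\sum_z\E\bigl[\Sigma_e\Sigma_z;\ \pi_k(z)=\pi_k(e)\bigr].
\]
The terms with $z\in B_{12r}$ contribute $O(m^{16})$. The other terms add up to $\E[\Sigma_e\Theta]$, where
\[
\Theta=\sum_{z\notin B_{12r},\ \pi_k(z)=\pi_k(e)}\Sigma_z,\qquad|\Theta|=O(nm^2).
\]

Resample $\omega$ on $B_{6r}$, and let $\Theta'$ be the new value of $\Theta$. It is independent of the original $\Sigma_e$, so $\E[\Sigma_e\Theta']=0$. The variables $\Sigma_z$ with $z\notin B_{12r}$ do not change. Hence $\Theta'=\Theta$ unless $M_k$ changes. Only $O(m^6\log n)$ sites can change their status, and each does so with probability $O(n^{-9/10})$. Thus
\[
\E(\Sigma^k_e)^2=O(m^{16})+O\bigl(m^2\cdot nm^2\cdot m^6n^{-9/10}\log n\bigr)=O(n^{1/4}).
\]
By mass transport, the left side equals $\E[(\sum_{g\in C_k}f_g)^2/|C_k|]$. Markov's inequality now gives
\[
\P\Bigl[|C_k|\ge n^{3/4},\ \Bigl|\sum_{g\in C_k}f_g\Bigr|>n^{-1/8}|C_k|\Bigr]=O(n^{-1/4}).
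\]
By mass transport again, the probability that $C_k$ is centred at a marker and has fewer than $n^{3/4}$ sites is at most $n^{3/4}\P[e\in M_k]=O(n^{-3/20})$. This proves the lemma for coarse scales.

\subsubsection*{Fine scales}

Put $\lambda=\log n$, and let $j_0$ be the largest index with $n_{j_0}\le n^\delta$. Then $k-j_0$ is bounded, $n_{j_0}\ge n^{\delta/2}$, and $f$ depends only on $B_{r_{j_0}}$. We show by induction on $j_0\le j\le k$ that
\begin{equation}\label{ind}
|\Sigma^j_e|\le n^\delta n_j^{1/2}\lambda^{O(1)}\quad\text{outside probability }\err_k.
\end{equation}
For $j=j_0$ this holds deterministically.

Let $j>j_0$, and let $b$ be the bound obtained for $j-1$. Put $\tilde\Sigma_z=\Sigma^{j-1}_z$ if $z\in M_{j-1}$ and $|\Sigma_z^{j-1}|\le b$, and put $\tilde\Sigma_z=0$ otherwise. By induction and Claim \ref{dense}, outside probability $\err_k$ we have $\tilde\Sigma_z=\Sigma^{j-1}_z$ for all $z\in B_{r_j}$. It also follows that $|\E\tilde\Sigma_z|=\err_k$.

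Using a maximal $r_{j-1}$-separated set, divide $B_{r_j}$ into $O(n_j/n_{j-1})$ pieces of diameter at most $2r_{j-1}$. Colour the pieces with $O(1)$ colours so that pieces of the same colour are more than $12r_{j-1}$ apart. Their variables $\tilde\Sigma_z$ are then independent from piece to piece. Since markers are separated, each piece contains at most $\lambda^{O(1)}$ points of $M_{j-1}$. Apply Hoeffding's inequality to each colour. For every fixed $F\subset B_{r_j}$ and every $t\ge1$, this gives
\[
\P\Bigl[\Bigl|\sum_{z\in F}\tilde\Sigma_z\Bigr|>t\,b\,(n_j/n_{j-1})^{1/2}\lambda^{O(1)}\Bigr]=O(e^{-t^2}).
\]
The set $\pi_j^{-1}(e)\subset B_{r_j}$ is determined by $M_j\cap B_{2r_j}$, which has at most $\lambda^{O(1)}$ points. So it has at most $\exp(\lambda^{O(1)})$ possible values $F$. A union bound over these values, with $t$ a large enough power of $\lambda$, proves (\ref{ind}).

Apply (\ref{ind}) with $j=k$ at all possible centres of $C_k$. Outside probability $\err_k$, we get $|\sum_{g\in C_k}f_g|\le n^{1/2+\delta}\lambda^{O(1)}$.

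If the centre $u$ is a marker, then $C_k\supset uB_{\rho_k/3}$. Indeed, for $g$ in this ball, $\nu_{k-1}(g)$ is within distance less than $\rho_k/2$ of $u$, so $u$ is its nearest marker. Hence $|C_k|\ge n\lambda^{-O(1)}$, and the lemma follows.\qed

\section{Two processes with a common factor}\label{s2}

\subsection{Fillings and ranks}

\begin{defn}
A \emph{filling} of a base $W$ is a process $Z=(W,\xi,Y)$, together with sets $Q_k=Q(\chi,\epsilon_k)$ for some block factor $\chi$ of $W$, such that:
\begin{enumerate}
\item[(i)] Given $W$, all the \emph{letters} $\xi_g$ and $Y_g$ are independent, and their conditional laws form block factors of $W$.
\item[(ii)] The conditional law of $Y_e$ is independent of each event $\{e\in Q_k\}$, and with positive probability it is not a point mass.
\end{enumerate}
The letter $\xi_g$ has \emph{rank} $0$, and $Y_g$ has rank $\min\{k\geq 0:g\notin Q_k\}$. The \emph{truncation} $Z^{[k]}$ is obtained by replacing all letters of rank greater than $k$ with a new blank symbol.
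\end{defn}

The \emph{information} of a letter is minus the logarithm of its conditional probability given $W$. The \emph{entropy} $\eta$ of the filling is the expected total information of $\xi_e$ and $Y_e$. By (ii),
\begin{equation}\label{ranks}
\E\bigl[\text{information of the letters of rank}\le k\text{ at }e\bigr]=\eta-\Theta(\epsilon_k).
\end{equation}

\begin{lem}\label{rel}
Let $Z$ and $Z'$ be fillings of the same base, with the same entropy. There is an isomorphism between them such that, outside probability $\err_k$, the restriction of $Z^{[k+3]}$ to $B_{10r_{k+3}}$ determines $(Z')^{[k]}_e$. The same holds with $Z$ and $Z'$ exchanged.
\end{lem}

\subsection{The isomorphism construction}

Take the cell system of Lemma \ref{cells}. Only finitely many conditional laws occur, so there is a constant $\kappa$ bounding the information of every letter in both fillings. Put $b_k=\sqrt{\epsilon_{k-1}\epsilon_k}$. This sequence decreases, and $\epsilon_k=o(b_k)$ and $b_k=o(\epsilon_{k-1})$.

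\subsubsection*{Step 1: Reading a cell}

We define the \emph{reading} $[Z]_C$ of a cell $C$, which consists of some of its letters with their values. The reading of a $0$-cell is empty.

For a $k$-cell $C$ with centre $u$, begin with the readings of its subcells. List the remaining letters of rank at most $k$ in $C$ by increasing rank. Break ties by the position of $u^{-1}g$ in the ordering of $G$, with $\xi_g$ before $Y_g$. Read these letters one at a time, for as long as the total information $I$ of all letters read so far is at most $(\eta-b_k)|C|-\kappa$. The final reading is called \emph{full} if $I>(\eta-b_k)|C|-\kappa$. Readings of $Z'$ are defined in the same way.

Given $W$, the possible readings are the leaves of a decision tree. So a reading has conditional probability $e^{-I}$, and it determines the readings of all smaller cells inside $C$. It involves only letters of rank at most $k$. By induction on $k$, we always have $I\le\max(\eta-b_k,0)|C|$. Consequently, for large $k$,
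\begin{equation}\label{count}
\text{a $k$-cell $C$ has at most }e^{(\eta-b_k)|C|}\text{ possible readings.}
\end{equation}

\begin{claim}\label{read}
Outside probability $\err_k$, we have $|C_k|\ge n_k^{3/4}$, and the reading of $C_k$ is full and contains every letter of rank at most $k-1$ in $C_k$.
\end{claim}

\begin{proof}
After adding independent uniform variables to $\omega$, we may regard $Z$ as a block factor of $\omega$. Apply Lemma \ref{cells} twice: to the centred information of the letters of rank at most $k$ at $e$, and to that of the letters of rank at most $k-1$. By (\ref{ranks}), outside probability $\err_k$ the following hold.
\begin{itemize}
\item The letters of rank at most $k$ in $C_k$ carry information at least $(\eta-O(\epsilon_k))|C_k|$. This exceeds $(\eta-b_k)|C_k|$.
\item The letters of rank at most $k-1$ in $C_k$ carry information at most $(\eta-\Theta(\epsilon_{k-1}))|C_k|$. This is less than $(\eta-b_k)|C_k|-\kappa$, since $\epsilon_{k-1}n_k^{3/4}\to\infty$.
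\end{itemize}
By the first point, the reading stops before the list ends, so it is full. The subcells supply only letters of rank at most $k-1$. So, by the second point, the reading does not stop before all such letters have been read.
\end{proof}

\subsubsection*{Step 2: Coupling the letters in a cell}

Given $W$, we define for every cell $C$ a coupling $\mu_C$ of the letters of $Z$ and $Z'$ in $C$. For $0$-cells it is the independent coupling.

Let $C$ be a $k$-cell with $k$ odd, and put
\[
\mathsf u=[Z]_C,\qquad\mathsf v=\bigl([Z']_{C'}\bigr)_{C'\text{ a subcell of }C}.
\]
The product of the couplings $\mu_{C'}$ induces a coupling of $\mathsf u$ and $\mathsf v$. Among all couplings of $\mathsf u$ and $\mathsf v$ whose support is contained in the support of that one, choose one with minimal support $\Gamma_C$. Extend it to $\mu_C$ by sampling the letters of $Z$ given $\mathsf u$ and, independently, the letters of $Z'$ given $\mathsf v$. For even $k$, exchange the roles of $Z$ and $Z'$.

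All choices are made as functions of the data in $C$, translated so that the centre is $e$. These data are the smaller cells with their centres, the conditional laws, and the ranks up to $k$. The construction is therefore equivariant. For large $k$, the data of $C_k$ are determined by $W$ on $B_{10r_k}$.

View $\Gamma_C$ as a bipartite graph. It is a forest: along a cycle we could alternately add and remove mass until an edge disappears. Suppose $\mathsf v$ has $y$ values, and $x$ values of $\mathsf u$ have two or more neighbours. Counting the edges at these $x$ values gives $2x\le x+y-1$. We obtain the marriage lemma of \cite{KS}:
\begin{equation}\label{marr}
\#\{\text{values of $\mathsf u$ with two or more neighbours}\}<\#\{\text{values of }\mathsf v\}.
\end{equation}

Earlier constraints persist. Let $C''\subset C$ be a $j$-cell with $1\le j<k$. The pair of readings attached to $C''$ is a function of $(\mathsf u,\mathsf v)$. By induction, it lies in $\Gamma_{C''}$ almost surely under the product of the $\mu_{C'}$. Since we only shrank the support of $(\mathsf u,\mathsf v)$, the same holds under $\mu_C$.

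\subsubsection*{Step 3: Proof of Lemma \ref{rel}}

Sample $W$, and then use the couplings $\mu_C$ independently in all $k$-cells. This gives an invariant joining of $Z$ and $Z'$. Let $\P$ be a weak limit of these joinings along a subsequence of $k\to\infty$. Each constraint $\Gamma_C$ concerns finitely many coordinates and holds a.s.\ in all later joinings. So under $\P$ all the constraints hold a.s.

Let $j$ be large and odd, and let $\mathsf u,\mathsf v$ be the readings attached to $C=C_j$. By (\ref{count}), $\mathsf v$ has at most $e^{(\eta-b_{j-1})|C|}$ values. A full reading has conditional probability at most $e^{\kappa-(\eta-b_j)|C|}$. By (\ref{marr}), the conditional probability that $\mathsf u$ is full and has two or more neighbours is therefore at most
\[
e^{\kappa-(b_{j-1}-b_j)|C|}.
\]
For large $j$ we have $b_{j-1}-b_j\ge\epsilon_j\ge n_j^{-1/2}$. So this bound is at most $\exp(\kappa-n_j^{1/4})$ when $|C|\ge n_j^{3/4}$.

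Apply Claim \ref{read} to $Z$ at level $j$ and to $Z'$ at level $j-1$. Outside probability $\err_{j-1}$, the reading $\mathsf u$ has exactly one neighbour, and that neighbour contains the letters of $Z'$ at $e$ of rank at most $j-2$. This event, and the values of those letters on it, are determined by $W$ on $B_{10r_j}$ and the letters of $Z$ of rank at most $j$ in $C_j$.

Taking the odd $j\in\{k+2,k+3\}$ gives the estimate of the lemma. Even $j$ gives the estimate in the other direction. Since $\P[e\in Q_k]\to0$ for both fillings, each of $Z$ and $Z'$ is a.s.\ a finitary function of the other. These functions are equivariant because $\P$ is invariant. Thus $\P$ is the graph of the required isomorphism.\qed

\section{The general case}\label{s3}

Let $X\sim p^G$ and $H=H(p)$. We may assume $H>0$. Let $N$ be an independent i.i.d.\ process with values in $\{0,1\}$ and $\P[N_e=1]=\alpha$, where $\alpha$ is small.

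\subsection{Erasing letters}

We consider sets $S\subset G$ given by equivariant finite-range rules, defined on all configurations of $(X,N)$. Put $\dens(S)=\P[e\in S]$. Let $X^S$ be $X$ with its letters in $S$ replaced by $*$. Let $X|_S$ be $X$ with its letters outside $S$ replaced by $*$.

\begin{defn}
We write $S\preceq S'$ if, in every configuration, $S\subset S'$ and neither set changes when letters of $X$ in $S'$ are altered.
\end{defn}

\begin{lem}\label{erase}
Suppose $S\preceq S'$. Then $(N,X^{S'})$ is a block factor of $(N,X^S)$, and $S$ is a block factor of $(N,X^{S'})$. Given $(N,X^{S'})$, the letters of $X$ in $S'$ are independent with law $p$.
\end{lem}

\begin{proof}
For the first two assertions, write a fixed letter in place of each $*$ and evaluate the rules for $S$ and $S'$.

For the last one, let $\tilde X$ be an independent copy of $X$ and let $\Lambda$ be finite. Exchanging $X_g$ with $\tilde X_g$ for all $g\in S'\cap\Lambda$ does not change $S'$. So this operation is an involution. It involves finitely many coordinates and preserves product weights, hence it preserves the measure. Letting $\Lambda$ increase to $G$, we see that replacing the letters of $X$ in $S'$ by those of $\tilde X$ preserves the law of $(X,N)$. The replacement leaves $(N,X^{S'})$ unchanged, and the assertion follows.
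\end{proof}

The next lemma rests on a pattern that cannot overlap its nearby translates. Such patterns are a standard tool in symbolic dynamics; see \cite{BCR} for general groups. We include the short argument needed here.

\begin{lem}\label{sets}
For all small enough $\alpha$ there are sets $K,L,E$ with
\[
K\preceq K\cup L\succeq L\preceq E\preceq G
\]
and $H(N_e)<H\cdot\min(\dens(K),\dens(L))$. Moreover, $K$ depends only on $X$, and $X^K$ is a base.
\end{lem}

\begin{proof}
Fix two letters $a\ne a'$ and a large integer $r$. Put $\Delta=B_{2r}\setminus\{e\}$. We claim that there is a pattern $w\in\{a,a'\}^\Delta$ such that for every $h\in\Delta$:
\begin{enumerate}
\item[(a)] $w(z)\ne w(h^{-1}z)$ for some $z\in\Delta\cap h\Delta$;
\item[(b)] $w(z)=a'$ for some $z\in\Delta\cap h\Delta$.
\end{enumerate}
Indeed, $B_{2r}\cap hB_{2r}$ contains a ball of radius $r$, so $|\Delta\cap h\Delta|\ge v(r)-2$. Each of the pairs $\{z,h^{-1}z\}$ meets at most two others, so at least a third of them can be chosen disjoint. For a uniformly random $w$, the probability that (a) or (b) fails for some $h$ is thus at most $2v(r)^2\,2^{-(v(r)-2)/3}$. This is less than $1$ for large $r$.

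Choose a set $\Pi$ of $\lceil\alpha^{-1/2}\rceil$ sites at mutual distances greater than $2r$. Define
\begin{align*}
K&=\{g:\ X_{gz}=w(z)\text{ for all }z\in\Delta\},\\
E&=\{ut:\ N_u=1,\ t\in\Pi\},\\
L&=\{g\in E:\ g\Delta\cap E=\emptyset\text{ and }X\equiv a\text{ on }g\Delta\}.
\end{align*}
The set $E$ depends only on $N$. The set $L$ depends only on $N$ and the letters of $X$ outside $E$. Hence $L\preceq E\preceq G$.

Put $S=K\cup L$. In no configuration does $S$ contain two sites $g$ and $gh$ with $h\in\Delta$. For two sites of $K$ this follows from (a). For one site of $K$ and one of $L$ it follows from (b), since $\Delta$ is symmetric. For two sites of $L$ it follows from the definition.

Now alter letters of $X$ in $S$. Given $N$, membership of $g$ in $K$ or $L$ depends only on the letters in $g\Delta$. So it is unchanged when $g\Delta\cap S=\emptyset$, and in particular for every $g\in S$. If $g\Delta$ meets $S$, then the previous paragraph shows that $g$ lies in neither set, before or after the alteration. Hence $K\preceq S$ and $L\preceq S$.

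The density of $K$ is positive and does not depend on $\alpha$. The sets $\Pi^{-1}$ and $\Delta\Pi^{-1}$ are disjoint, so as $\alpha\to0$,
\[
\dens(L)=\bigl(1-(1-\alpha)^{|\Pi|}\bigr)(1-\alpha)^{|\Delta\Pi^{-1}|}\,p(a)^{|\Delta|}\sim\alpha^{1/2}p(a)^{|\Delta|}.
\]
Since $H(N_e)=O(\alpha\log(1/\alpha))$, the entropy inequality holds for small $\alpha$.

Finally, let $g\ne e$. If $X_e=a'$ and $X\equiv a$ on $\Delta\cup\{g\}$, then $e\notin K$ and $X^K_e=a'\ne X^K_g$. This event has positive probability, so $X^K$ is a base.
\end{proof}

\subsection{A chain of isomorphisms}

For each $S\in\{K,\,K\cup L,\,L,\,E,\,G\}$, let $Y^S$ be a finite-alphabet i.i.d.\ process, independent of $(X,N)$, with
\[
H(Y^S_e)=\dens(S)H-H(N_e).
\]
This number is positive by Lemma \ref{sets}. Put $\mathcal X_S=(N,X^S,Y^S)$. We link the processes
\begin{equation}\label{chain}
X,\quad\mathcal X_K,\quad\mathcal X_{K\cup L},\quad\mathcal X_L,\quad\mathcal X_E,\quad\mathcal X_G .
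\end{equation}

First we fix ranks, once for each process. The letters of $X|_K$ and of $Y^K$ are ranked using $\chi=\mathbf 1_K$. The letters of every other $Y^S$ are ranked using $\chi=N$. All remaining coordinates are kept in every truncation. Here $X$ is identified with $(X^K,X|_K)$.

\emph{The first link.} Over the base $X^K$, consider the fillings
\[
(X^K,\ *,\ X|_K)\qquad\text{and}\qquad(X^K,\ N,\ Y^K),
\]
where $*$ denotes a constant process. The first satisfies condition (i) of a filling by Lemma \ref{erase}. It satisfies (ii) because $B_{r_*}$ is disjoint from the balls $t_iB_{r_*}$ of Section \ref{rare}. Both fillings have entropy $\dens(K)H$.

\emph{The other links.} Let $S\preceq S'$ be consecutive sets in Lemma \ref{sets}. The process $W=(N,X^{S'})$ is a base, since it contains $N$. By Lemma \ref{erase},
\[
(W,\ X|_{S'\setminus S},\ Y^S)\qquad\text{and}\qquad(W,\ *,\ Y^{S'})
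\]
are fillings of $W$. Note that when $S=K$, the process $\mathbf 1_K$ that defines the ranks is a block factor of $W$. The first filling is a block recoding of $\mathcal X_S$, and the second is $\mathcal X_{S'}$. Their entropies agree, because
\[
(\dens(S')-\dens(S))H+H(Y^S_e)=H(Y_e^{S'}).
\]

The recodings commute with truncation. So Lemma \ref{rel} gives an isomorphism between each two neighbours in (\ref{chain}), with the following property in both directions:
\begin{equation}\label{link}
\parbox{0.82\textwidth}{outside probability $\err_k$, the $(k+3)$-truncation of the input on $B_{11r_{k+3}}$ determines the $k$-truncation of the output at $e$.}
\end{equation}

\subsection{Proof of the main theorem}

Choose $\alpha$ small enough for both $p$ and $q$. The last process $\mathcal X_G$ is just $(N,Y^G)$, where $H(Y^G_e)=H-H(N_e)$. We may therefore use the same process, with the same ranks, for $p$ and for $q$. Joining the two chains gives an isomorphism $\phi$ from $p^G$ to $q^G$. Both $\phi$ and $\phi^{-1}$ are compositions of ten maps satisfying (\ref{link}). For each process in the chains, the $k$-truncation blanks a letter at $e$ with probability $O(\epsilon_k)$.

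\emph{Arbitrary groups.} Use coarse scales. By (\ref{link}), each of the ten maps has
\[
\P[R>11r_{k+3}]=O(n_k^{-1/8}).
\]
Since $v(11r_{k+4})\le n_{k+4}^{11}=O(n_k^{11\cdot10^8})$, it follows that $\P[R>r]=O(v(r)^{-c_0})$ with $c_0=10^{-10}$.

Suppose two composable maps $\psi$ and $\psi'$ have tails $O(v(r)^{-c})$, where $c\le1$. By transitivity of determination,
\[
\P[R_{\psi'\circ\psi}>r+s]\le\P[R_{\psi'}>s]+v(s)\,\P[R_\psi>r].
\]
Let $s$ be the largest integer with $v(s)\le v(r)^{c/2}$. Then $s\le r$ and $v(s)\asymp v(r)^{c/2}$, so the right side is $O(v(r)^{-c^2/2})$. As $v(2r+1)=O(v(r)^2)$, the composition has tail $O(v(r)^{-c^2/4})$. Nine applications give (\ref{tail}) with an absolute constant $c$.

\emph{Polynomial growth.} Use fine scales. A union bound over $n_k^{O(1)}$ events of probability $\err_k$ again has probability $\err_k$. So (\ref{link}) can be iterated. Outside probability $\err_k$, the input of $\phi$ on $B_{110r_{k+30}}$ determines the $k$-truncation of its output at $e$. Hence
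\[
\P[R_\phi>110r_{k+30}]=O(\epsilon_k),
\]
and the same holds for $\phi^{-1}$. Since $v(110r_{k+31})\asymp n_k^{(1+\delta)^{31}}$, we obtain (\ref{tail}) with
\[
c=\frac{1/2-2\delta}{(1+\delta)^{31}}.
\]
This tends to $\frac12$ as $\delta\to0$, which completes the proof of Theorem \ref{main}.\qed

\section{Obstructions}\label{s4}

Let $X\sim p^G$, $X'=\phi(X)$, $R=R_\phi$ and $H=H(p)=H(q)$. Put
\[
\iota_g=-\log p(X_g),\qquad\jmath_g=-\log q(X'_g).
\]

\subsection{Proof of Theorem \ref{obs}(i)}

We start from the comparison of cylinder probabilities used in \cite{HP}, and differentiate it along a family of tilted measures. We use Davis's inequality \cite{D}: for a martingale started at $0$, the expected supremum of its absolute value is at most a constant times the expected square root of the sum of its squared increments.

Reveal $X$ in the order $s_1,s_2,\dots$. Then $V$ is a stopping time, and $\jmath_e$ is known at time $V$. Let $S_n=\sum_{i\le n}(\iota_{s_i}-H)$. By Davis's inequality, $S^*=\max_{n\le V}|S_n|$ is integrable. Put
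\[
\gamma=\E[(\jmath_e-H)S_V].
\]
We show that $\gamma=\sigma_p^2$ and that $\gamma\le\sigma_p\sigma_q$. Together these give $\sigma_p\le\sigma_q$.

For small $t\ne0$, let $\P_t$ be the product measure with marginal proportional to $p^{1+t}$. Its density on the first $n$ letters is $L_n=\exp(-tS_n-n\psi(t))$, where $\psi(t)=O(t^2)$. Let $\tau$ be the first $n$ with $|S_n|>1/|t|$ or $n>t^{-2}$, and let $\mathcal G=\{V<\tau\}$. Both $\mathcal G$ and $\jmath_e\mathbf 1_{\mathcal G}$ are functions of the pattern of $X$ on a finite ball $B$, so they make sense under $\P_t$.

Since $S^*$ and $V^{1/2}$ are integrable,
\[
\P[\mathcal G^c]\le\P[S^*>1/|t|]+\P[V>t^{-2}]=o(t).
\]
The density $L_\tau$ is bounded uniformly in $t$, so $\P_t[\mathcal G^c]=o(t)$ as well. As $t\to0$, the variable $t^{-1}(L_V-1)\mathbf 1_{\mathcal G}$ converges a.s.\ to $-S_V$, and it is dominated by a constant times $|S_V|+V^{1/2}$. Therefore
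\begin{equation}\label{resp}
\E_t[\jmath_e\mathbf 1_{\mathcal G}]=H-t\gamma+o(t),\qquad\text{while}\qquad\E_t\iota_e=H-t\sigma_p^2+o(t).
\end{equation}

Let $\Lambda$ be finite, and write $\mathcal G_g$ for the translate of $\mathcal G$ to $g$. A pattern of $X$ on $\Lambda B$ forces the value of $X'_g$ at each $g\in\Lambda$ where $\mathcal G_g$ occurs. The $\P$-probability of the pattern is at most the probability that $X'$ takes those values. So, for every pattern,
\[
\sum_{g\in\Lambda B}\iota_g\ge\sum_{g\in\Lambda}\jmath_g\mathbf 1_{\mathcal G_g}.
\]
Take expectations under $\P_t$, and use amenability to let $|\Lambda B|/|\Lambda|\to1$. This gives $\E_t\iota_e\ge\E_t[\jmath_e\mathbf 1_{\mathcal G}]$. As $t$ can have either sign, (\ref{resp}) yields $\gamma=\sigma_p^2$.

Now let $\Omega\supset B_r$ be finite. Letters that are not revealed by time $V$ are independent of those that are. Hence
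\[
\Cov\Bigl(\jmath_e,\sum_{g\in\Omega}\iota_g\Bigr)=\E\Bigl[(\jmath_e-H)\sum_{g\in\Omega\cap B_R}(\iota_g-H)\Bigr].
\]
By Davis's inequality, this differs from $\gamma$ by $O(\E[V^{1/2};R>r])$, uniformly in $\Omega$. Summing translates and using the Cauchy--Schwarz inequality, we get
\[
|\Lambda|\bigl(\gamma-O(\E[V^{1/2};R>r])\bigr)\le\Cov\Bigl(\sum_{g\in\Lambda}\jmath_g,\sum_{g\in\Lambda B_r}\iota_g\Bigr)\le\sigma_p\sigma_q\,|\Lambda|^{1/2}|\Lambda B_r|^{1/2}.
\]
Let $|\Lambda B_r|/|\Lambda|\to1$, and then let $r\to\infty$. We obtain $\gamma\le\sigma_p\sigma_q$.\qed

\subsection{Proof of Theorem \ref{obs}(ii)}

Put $u_g=\iota_g-\jmath_g$. The following lemma uses the invariance of the Radon--Nikodym cocycle under finite changes, an idea that goes back to Krieger \cite{K}.

\begin{lem}\label{null}
Suppose $\phi$ is an isomorphism and $\E V<\infty$. If $f$ depends on finitely many letters of $X$, then $\sum_g\Cov(f,u_g)=0$.
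\end{lem}

\begin{proof}
Let $f$ depend on $X_\Lambda$, and obtain $\tilde X$ by resampling $X$ on $\Lambda$. Almost surely, $\phi(X)$ and $\phi(\tilde X)$ agree at every site whose coding ball misses $\Lambda$. The expected number of other sites is at most $|\Lambda|\,\E V$.

Let $\tau$ be a permutation of the patterns on $\Lambda$, acting on configurations. The Jacobian of $\tau$ with respect to $p^G$ is $\exp\sum_g(\iota_g(x)-\iota_g(\tau x))$. By the previous paragraph, $\phi\tau\phi^{-1}$ changes a.e.\ configuration at finitely many sites. Its domain thus splits into countably many pieces, on each of which it replaces one fixed finite pattern by another. So its Jacobian with respect to $q^G$ at $\phi(x)$ is $\exp\sum_g(\jmath_g(x)-\jmath_g(\tau x))$. Since $\phi$ is an isomorphism, the two Jacobians agree a.e.

There are finitely many $\tau$, so $\sum_g(u_g(X)-u_g(\tilde X))=0$ a.s. As $\tilde X$ is independent of $X_\Lambda$, we have
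\[
\Cov(f,u_g)=\E\bigl[f(X)\,(u_g(X)-u_g(\tilde X))\bigr].
\]
Sum over $g$, using dominated convergence.
\end{proof}

Fix $2\le k\le m-1$. For $f^1,\dots,f^k$ in the linear span of $\iota_e$ and $\jmath_e$, put
\[
\langle f^1,\dots,f^k\rangle=\sum_{g_2,\dots,g_k\in G}\cum(f^1_e,f^2_{g_2},\dots,f^k_{g_k}),
\]
where $\cum$ is the joint cumulant. Recall that the joint cumulant is symmetric and multilinear. It is bounded by a constant times the product of the $L^k$ norms, and it vanishes when the variables split into two independent groups.

We check that the series converges absolutely. Write $\jmath_e=\sum_r\jmath_e\mathbf 1\{R=r\}$. The $r$th term depends only on $X_{B_r}$, and its $L^k$ norm is $O(v(r)^{-m^2/k})$. The function $\iota_e$ is a single term with $r=0$. For terms with radii $a_1,\dots,a_k$, the cumulant vanishes unless the intersection graph of the balls $g_iB_{a_i}$ is connected, where $g_1=e$. Counting along spanning trees, this leaves at most $k^{k-2}\prod_iv(a_i)^{k-1}$ choices of $(g_2,\dots,g_k)$. Since $m^2/k>k+2$, the fully expanded series is bounded by a constant times
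\[
\Bigl(\sum_rv(r)^{k-1-m^2/k}\Bigr)^k<\infty.
\]
So $\langle\cdot\rangle$ is a multilinear form. It is symmetric by invariance.

The form vanishes when one argument is $u_e$. To see this, put that argument last, expand the others into terms as above, and fix $g_2,\dots,g_{k-1}$. The cumulant then equals $\Cov(f,u_{g_k})$, where $f$ is a polynomial in the other $k-1$ variables and does not depend on $g_k$. The sum over $g_k$ is zero by Lemma \ref{null}.

Replacing the arguments one at a time, we get $\langle\iota_e,\dots,\iota_e\rangle=\langle\jmath_e,\dots,\jmath_e\rangle$. Both $(\iota_g)$ and $(\jmath_g)$ are i.i.d., so this says that $\iota_e$ and $\jmath_e$ have the same $k$th cumulant. Their means agree too. Thus their moments agree up to order $m-1$. Together they take at most $m$ values, so they have the same law.

Finally, for $x>0$ the number of entries of $p$ equal to $x$ is $x^{-1}\P[\iota_e=-\log x]$. The same formula holds for $q$ and $\jmath_e$. Hence $q$ is a permutation of $p$.\qed

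\subsection{Proof of Corollary \ref{cor}}

If $D=\infty$, then (\ref{tail}) gives finite moments of all orders. If $D<\infty$, then Theorem \ref{main} gives tails $O(r^{-cD})$ for any prescribed $c<\frac12$, and hence any prescribed moment below $D/2$. Conversely, when $D<\infty$ the group is amenable, and $\E R^{D/2}<\infty$ is equivalent to $\E\,v(R)^{1/2}<\infty$. If this holds for both $\phi$ and $\phi^{-1}$, Theorem \ref{obs}(i) gives $\sigma_p=\sigma_q$. This proves (i).

If $G$ has exponential growth, then (\ref{tail}) is an exponential bound. Otherwise $v(r)=e^{o(r)}$, so an exponential tail for $R_\phi$ makes all moments of $v(R_\phi)$ finite. By Theorem \ref{obs}(ii), $q$ is then a permutation of $p$. This proves (ii).\qed

\end{document}
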